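\documentclass[11pt, a4paper]{amsart}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\newcommand\FF{{\mathbb F}}
\newcommand\NN{{\mathbb N}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\m{{\mathfrak m}}
\newcommand\M{{\mathfrak M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\iso}{\mathrm{iso}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ps}[1]{[\![#1]\!]}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\trdeg}{trdeg}
\def\markdef{\bf }

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
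\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}

\begin{document}

\title[Zilber--Pink in positive characteristic]{The Zilber--Pink conjecture for abelian varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the abelian varieties in characteristic $p$ for which the Zilber--Pink conjecture is true. They are exactly those whose isotrivial part has dimension at most one. More generally, we prove a non-density theorem with optimal codimension in every abelian variety. No condition is imposed on the $p$-rank or the Newton polygon.

The proof rescales an iterative derivation separately on the isogeny factors. Its main new ingredient is an inequality of Ax type for non-constant abelian varieties with arbitrary slopes.
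\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A subvariety $X$ of an abelian variety $A$ is not expected to meet a subgroup of codimension larger than $\dim X$. The Zilber--Pink conjecture makes this precise. For a subvariety $Y\subseteq A$, the \textit{defect} $\delta(Y)$ is the codimension of $Y$ in the smallest torsion coset containing it. A subvariety $Y\subseteq X$ is \textit{optimal} in $X$ if $\delta(Y')>\delta(Y)$ whenever $Y\subsetneq Y'\subseteq X$. In the formulation of Habegger and Pila \cite{HP}, the conjecture for $A$ says that every $X\subseteq A$ has only finitely many optimal subvarieties.

In characteristic zero, the case of curves over $\overline{\QQ}$ is proved in \cite{HP}. Barroero and Dill \cite{BD} reduced the general case to abelian varieties over $\overline{\QQ}$, and these are treated in the recent preprint \cite{OA}.

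In characteristic $p$ some restriction is needed, since every point over $\overline{\FF}_p$ is torsion. Subgroups of dimension zero lead to the Manin--Mumford and Mordell--Lang problems, which have been studied extensively (see \cite{Hr}, \cite{PR}, \cite{Zi}, \cite{Am}). The problem of carrying the Zilber--Pink conjecture itself over to positive characteristic was taken up by Masser \cite{Ms}. He stated a conjecture for curves in tori and proved it in dimension three; a solution is announced in \cite{Gr}. We know of no published result for subgroups of positive dimension in non-isotrivial abelian varieties.

Call an abelian variety \textit{isotrivial} if it is isogenous to one defined over $\overline{\FF}_p$, and let $\tau(A)$ be the dimension of the largest isotrivial abelian subvariety of $A$. We prove the following.

\begin{mainthm} (Theorems \ref{thm:non-density} and \ref{thm:zp})
Let $A$ be an abelian variety over an algebraically closed field $K$ of characteristic $p>0$.
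\begin{enumerate}
\item The Zilber--Pink conjecture holds for $A$ if and only if $\tau(A)\leq 1$.
\item Let $X\subseteq A$ be a subvariety which lies in no translate of a proper abelian subvariety, and let $\Gamma\subseteq A(K)$ be a subgroup with $\dim_\QQ\Gamma\otimes\QQ<\infty$. Then the union of the sets $X\cap(\Gamma+B)$, over all abelian subvarieties $B$ with
\[ \codim B>\dim X+\max\{\tau(A)-1,0\}, \]
is not Zariski dense in $X$.
\end{enumerate}
\end{mainthm}

The bound in (2) is optimal for every $A$ (Example \ref{ex:sharp}). For $\tau(A)\geq 2$ we do not classify the individual subvarieties for which the conjecture fails.

Maurischat \cite{Ma} observed that an iterative derivation need not be kept fixed: one may substitute for its formal variable until it is in a normal form. In particular, an iterative derivation which begins in degree $p^d$ is normalised by taking $T^{p^d}$ as the new variable \cite[Lemma 2.2, proof of Thm.~4.1]{Ma}. The unlikely points on $X$ may have unbounded degree of inseparability, and we apply a variant of this normalisation, by powers of Frobenius, with a different exponent for each point and each isogeny factor (Lemma \ref{lem:rescaling}). A dense sequence of unlikely points then has a limit which satisfies an iterative differential equation. As in the Kovacic trick \cite[Prop.~4.3]{Ma}, we compare transcendence degrees before and after adjoining new constants. For this, two things have to be shown:
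\begin{enumerate}
\item solutions of such an equation have large transcendence degree over the compositum of the base field and the new constants, unless they have a non-zero quotient which is algebraic over it, and
\item an algebraic quotient satisfies no such equation, unless it has an isotrivial factor.
\end{enumerate}
These are proved in Sections \ref{sec:ax} and \ref{sec:algebraic}.

The first statement is modelled on Ax's theorem \cite{Ax}. Versions in characteristic $p$ for constant groups are proved in \cite{Ko} and announced in \cite{Gr}. The strategy of showing that a transverse germ is constant, and hence a group, also appears in \cite{BNS}, and it is related to the jet space argument of \cite{PZ}. The obstacle in our setting is the Newton polygon. If the formal group of $A$ has several slopes, parallel transport is not given by ordinary power series, and a parallel germ is not obviously constant. We overcome this by comparing the rates at which multiplication by $p$ contracts the different slopes (Lemma \ref{lem:slopes}). Slopes were used for a related purpose in P.~Ziegler's proof of the Mordell--Lang theorem \cite{Zi}.

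Besides standard facts, we use the Dieudonn\'e--Manin classification and two theorems of de Jong \cite{dJ}. No case of Mordell--Lang or of Ax's theorem is assumed.

\section{Notation}

This section fixes the fields, rings and formal groups that we work with. Throughout, $k=\overline{\FF}_p$. Varieties are irreducible, and subvarieties are closed.

For a subvariety $V$ of an abelian variety $A$, we write $\gen{V}$ for the smallest abelian subvariety containing $V-V$. For large $l$, the alternating sum $V^{2l}\to\gen{V}$ is surjective. We say that $V$ {\markdef generates} $A$ if $\gen{V}=A$. If $A$ is defined over an algebraically closed field $E$ and $x$ is a point over a larger field, then $\loc(x/E)$ is the subvariety over $E$ with generic point $x$. The largest isotrivial abelian subvariety of $A$ is $A^{\iso}$, and the formal group of $A$ is $\hat A$.

Abelian subvarieties, and homomorphisms of abelian varieties or of $p$-divisible groups, do not change under extensions of algebraically closed fields. We use this without comment.

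\begin{lem}\label{lem:independent}
Let $E_1,E_2$ be algebraically closed fields which are linearly disjoint over $k$, and let $A_j$ be an abelian variety over $E_j$. Assume $A_1^{\iso}=0$. Then
\begin{enumerate}
\item $A_1$ and $A_2$ have no common simple isogeny factor over $\overline{E_1E_2}$,
\item $A_1(E_1E_2)=A_1(E_1)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), spread out a simple factor of $A_2$ over a $k$-variety $S$. An isogeny to a factor of $A_1$ spreads out over a variety dominating $S_{E_1}$. As $S(k)$ is dense in $S_{E_1}$, we can specialise it above a $k$-point, so this factor of $A_1$ is isotrivial. For (2), a point is a rational map $S_{E_1}\dashrightarrow A_1$ for some $k$-variety $S$. It factors through the Albanese variety, which is isotrivial, and is therefore constant.
\end{proof}

\subsection*{Iterative derivations}

Up to the end of Section \ref{sec:algebraic}, $K$ is an algebraic closure of $k(t)=k(t_1,\dots,t_e)$.

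For a perfect field $E$, let $R_E$ be the ring of series $\sum a_nT^n$ in $T=(T_1,\dots,T_e)$, with $a_n\in E$ and $n\in\NN[1/p]^e$, which have finitely many terms below each total degree $|n|$. The order of a series is denoted by $v$. The iterative derivation $t_j\mapsto t_j+T_j$ of $k(t)$ extends, by Hensel's lemma and by taking $p$-th roots, to
\[ \theta:K\to R_K,\qquad \theta(a)=\sum\nolimits_n\theta^{(n)}(a)T^n. \]
Let $K_1$ be the separable closure of $k(t)$. For $\eps\in p^{\ZZ}$ put $K_\eps=\{a^\eps\mid a\in K_1\}$. An element of $K_1$ with vanishing first derivatives is a $p$-th power in $K_1$. Hence
\begin{equation}\label{eq:depth}
K_\eps=\{a\in K\mid v(\theta(a)-a)\geq\eps\},
\end{equation}
and the field of constants of $\theta$ is $\bigcap K_\eps=k$.

Fix a non-principal ultrafilter on $\NN$. Limits over $i\in\NN$, and the words ``almost all $i$'', refer to it. Let $K^*$ and $L_\eps$ be the ultrapowers of $K$ and $K_\eps$, and put
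\[ L=\bigcup\nolimits_\eps L_\eps,\qquad C=\bigcap\nolimits_\eps L_\eps,\qquad F=\overline{KC}\subseteq L. \]
The fields $L$ and $C$ are algebraically closed. Applying the $\theta^{(n)}$ componentwise gives $\theta:L\to R_L$, with field of constants $C$.

If a subspace of $L^N$ or $K^N$ is stable under all $\theta^{(n)}$, then its reduced echelon basis has constant entries. Indeed, for $n\neq0$ the map $\theta^{(n)}$ sends a basis vector to a vector of the subspace whose pivot entries vanish. Applied to the $K$-linear relations among elements of $C$, this shows that $K$ and $C$ are linearly disjoint over $k$.

Let $\cO$ be the valuation ring of the completed algebraic closure of $L(\!(\pi)\!)$, with valuation $v$ and maximal ideal $\m$. Let $R$ be the completion of $\cO[T^{1/p^\infty}]$ for the valuation $v(\sum a_nT^n)=\min(v(a_n)+|n|)$. It is a perfect local domain containing $R_L$, with residue field $L$. Its maximal ideal is $\M$, and $I_r=\{v\geq r\}$. The valuation of a tuple is the minimum over its entries.

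A {\markdef section} on a subfield $E\subseteq L$ is a homomorphism $s:E\to R$ with $s(a)\equiv a \bmod\M$. The inclusion and $\theta$ are examples. Base change along $s$ is denoted by a superscript $s$. A section has at most one extension to an algebraic extension of $E$ (compare \cite[Lemma 2.3]{Ma}). With Hensel's lemma, this shows that $\theta(F)\subseteq R_F$. A section with values in $\cO$ extends to a section $L\to\cO$: lift a transcendence basis, then use Hensel's lemma and $p$-th roots.

\subsection*{Germs and formal groups}

A {\markdef germ} $Z$ is the formal spectrum of a reduced quotient of $L\ps{z_1,\dots,z_N}$. A {\markdef curve} in $Z$ is a morphism $\Spf L\ps{u}\to Z$. For a section $s$ on $L$, the set $Z^s(\M)\subseteq\M^N$ is the zero set of the equations of $Z$ with $s$ applied to their coefficients. If $s$ has values in $\cO$, we define $Z^s(\m)$ likewise. The following facts will be used.
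\begin{itemize}
\item[(G1)] A morphism of germs $f$ satisfies $v(f^s(z))\geq v(z)$. If $f$ is finite, then also $v(z)\geq\kappa\,v(f^s(z))$. One can take $\kappa=1/l$ if the $l$-th powers of the coordinates lie in the ideal generated by the components of $f$.
\item[(G2)] A finite surjective morphism $D\to Z$ maps $D^s(\m)$ onto $Z^s(\m)$.
\item[(G3)] A series which vanishes on all curves in $Z$, or on $Z(\m)$, vanishes on $Z$. Products of germs are reduced.
\end{itemize}

For $\lambda=a/b\in(0,1]$ in lowest terms, let $\G_\lambda$ be the $p$-divisible formal group over $\FF_p$ of dimension $a$ and height $b$ described in \cite[\S5]{dJO}. Its Frobenius $\Fr:z\mapsto z^p$ satisfies $\Fr^b=p^a$, and its endomorphism ring over $k$ is the maximal order of a division algebra over $\QQ_p$. A {\markdef standard group} $\G$ is a finite product of groups $\G_\lambda$. We write $\G^\lambda$, $\G^{\geq\lambda}$, $\G^{>\lambda}$ for the products of the factors with the indicated slopes.

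By the Dieudonn\'e--Manin theorem, every $p$-divisible formal group over an algebraically closed field is isogenous to a standard group, and the isogeny category is semisimple. Isogenies divide a power of Frobenius, so they are bijective on $\m$-points.

By a {\markdef subgroup} of $\G$ we mean a reduced closed formal subgroup $H$. It is smooth and $p$-divisible. The homomorphisms $\G\to\G_\lambda$ which kill $H$ form a saturated submodule, hence a direct summand, of a free module over the maximal order. Therefore $H$ is a direct factor defined over $k$, and both $H$ and $\G/H$ are standard.

Since $R$ is perfect, $\G(\M)$ is a $\QQ_p$-vector space. For sufficiently divisible $n$,
\begin{equation}\label{eq:rate}
v(p^nz)=p^{n/\lambda}\,v(z)\qquad\text{for } z\in\G^\lambda(\M).
\end{equation}
In a finite-dimensional subspace, the $\ZZ_p$-module $\{v\geq\eps\}$ therefore contains no line, and so it is compact.

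\section{Manin maps and parallel transport}\label{sec:manin}

Here we attach an iterative differential equation to a point of an abelian variety. The construction is Drinfeld's rigidity argument (see \cite[\S1.1]{Ka}).

Let $A$ be an abelian variety over $L$. Choose $\eps$ such that $A$, together with local parameters at the origin, is defined over $L_\eps$. Then $A$ and $A^\theta$ agree over $R/I_\eps$. Let $\tilde A(\cO)$ be the group of sequences $\tilde a=(a_0,a_1,\dots)$ in $A(\cO)$ with $pa_{n+1}=a_n$. We call $\tilde a$ a {\markdef lift} of $a_0$. The lifts of $0$ in $\tilde A(L)$ form the Tate module $T_pA$.

Choose $a_n'\in A^\theta(R)$ congruent to $a_n$ modulo $I_\eps$. We have $v(pz)\geq p\,v(z)$ on $\hat A^\theta(\M)$. Hence
\[ [\tilde a]:=\lim_n p^na_n'\in A^\theta(R) \]
exists, does not depend on the choices, and is congruent to $p^na'_n$ modulo $I_{p^n\eps}$.

\begin{defn}
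The {\markdef Manin map} $\mu$ and the {\markdef parallel transport} $h$ are
\begin{align*}
\mu&:\tilde A(L)\to\hat A^\theta(\M), & \mu(\tilde a)&=\theta(a_0)-[\tilde a],\\
h&:\hat A(\m)\to\hat A^\theta(\M), & h(z)&=[(p^{-n}z)_n].
\end{align*}
\end{defn}

Both maps are additive and commute with homomorphisms of abelian varieties. We have $h(z)\equiv z\bmod I_\eps$, and $v(\mu(\tilde a))\geq\eps$ if $a_0\in A(L_\eps)$. If $A$ is defined over $C$, then $h(z)=z$ and $\mu(\tilde a)=\theta(a_0)-a_0$.

A point {\markdef has coefficients in} $E$ if its coordinates lie in $R_E$. If $E$ is $K$ or $F$, and $A$ and $\tilde a$ are defined over $E$, then $\mu(\tilde a)$ has coefficients in $E$.

\begin{lem}\label{lem:cocycle}
Let $E$ be $K$ or $F$. Let $A$ and a homomorphism $\phi:\hat A\to\G$ to a standard group be defined over $E$. Let $\tilde x\in\tilde A(L)$ be a lift of $x$ such that $\phi^\theta\mu(\tilde x)$ has coefficients in $E$. Then every section $s:L\to\cO$ which is the identity on $E$ satisfies
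\[ \phi^\theta h\bigl(s(x)-x\bigr)=\phi^\theta\bigl(s\theta(x)-\theta(x)\bigr), \]
where $s$ acts on $R_L$ coefficientwise.
\end{lem}

\begin{proof}
The map $s:R_L\to R$ is $R_E$-linear and continuous, so $s[\tilde x]=[s\tilde x]$. All terms of $s\tilde x-\tilde x$ lie in $\hat A(\m)$, so $[s\tilde x]-[\tilde x]=h(s(x)-x)$. Hence
\[ s\mu(\tilde x)-\mu(\tilde x)=s\theta(x)-\theta(x)-h\bigl(s(x)-x\bigr). \]
By hypothesis, $\phi^\theta$ kills the left-hand side.
\end{proof}

\begin{defn}
Let $\G$ be a standard group. A $\QQ_p$-linear map $g:\G(\m)\to\G(\M)$ is {\markdef unipotent} if $g(z)-z\in\G^{>\lambda}(\M)$ for all $\lambda$ and all $z\in\G^\lambda(\m)$. A homomorphism $\phi:\hat A\to\G$ is {\markdef horizontal} if $\phi^\theta\circ h=g\circ\phi$ for some unipotent $g$.
\end{defn}

\begin{prop}\label{prop:transport}
Let $A$ and an isogeny $\chi:\hat A\to\G$ to a standard group be defined over $K$, and put $g=\chi^\theta\circ h\circ\chi^{-1}$.
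\begin{enumerate}
\item For every $z\in\G(\m)$, the points $\Fr^ng\,\Fr^{-n}(z)$ converge to $z$ as $n\to\infty$.
\item The map $g$ is unipotent.
\item Let $\Gamma\subseteq A(K)$ have finite rank, and let $\tilde\Gamma\subseteq\tilde A(K)$ be the group of all lifts of its elements. Then $\chi^\theta\mu(\tilde\Gamma)$ spans a finite-dimensional $\QQ_p$-vector space.
\end{enumerate}
\end{prop}

\begin{proof}
Let $q=p^n$, and let $\chi^{(q)}:\hat A^{(q)}\to\G$ be the Frobenius twist of $\chi=\sum\chi_Jz^J$. As $h$ commutes with the relative Frobenius $A\to A^{(q)}$, we have
\[ \Fr^ng\,\Fr^{-n}=(\chi^{(q)})^\theta\circ h\circ(\chi^{(q)})^{-1}. \]
Put $z_q=(\chi^{(q)})^{-1}(z)$. By (G1), $v(z_q)\geq\kappa\,v(z)$ with $\kappa$ independent of $q$. Moreover $h(z_q)\equiv z_q\bmod I_{q\eps}$. Modulo $I_{q\eps}$, the coordinates of $\Fr^ng\,\Fr^{-n}(z)$ and $z$ therefore differ by $\sum_J(\theta(\chi_J)-\chi_J)^qz_q^J$. Each term tends to zero with $n$, and the terms of large degree are uniformly small. This proves (1).

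An additive map from a finitely generated $\ZZ_p$-module to $\G(I_r)$, $r>0$, is continuous and hence $\ZZ_p$-linear. This applies to $g$ on $\ZZ_pz$, so $g$ is $\QQ_p$-linear. Let $z\in\G^\lambda(\m)$, and let $w$ be the component of $g(z)-z$ of slope $\lambda'$. For sufficiently divisible $n$, the same component of $\Fr^ng\,\Fr^{-n}(z)-z$ is $p^{(\lambda'-\lambda)n}w$. By (1), $w=0$ if $\lambda'\leq\lambda$. This proves (2).

For the same reason, $\chi^\theta\mu$ is $\ZZ_p$-linear on $T_pA$. As $\tilde\Gamma/T_pA=\Gamma$, part (3) follows.
\end{proof}

\section{An inequality of Ax type}\label{sec:ax}

The aim of this section is a lower bound for the transcendence degree of a solution.

\begin{thm}\label{thm:ax}
Let $A$ be an abelian variety over $F$, and let $\phi:\hat A\to\G$ be horizontal. Let $\tilde x\in\tilde A(L)$ be a lift of $x$ such that $\phi^\theta\mu(\tilde x)$ has coefficients in $F$. Put $V=\loc(x/F)$ and $N=\gen{V}$. Then
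\[ \dim\phi(\hat N)\leq\dim V. \]
\end{thm}

The image of a morphism of germs need not be a germ. The first lemma shows that this difficulty does not arise at a generic point.

\begin{lem}\label{lem:image}
Let $A$ and $\phi:\hat A\to\G$ be defined over an algebraically closed field $E\subseteq L$. Let $x\in A(L)$ and $V=\loc(x/E)$. Let $W$ be the germ of $V_L$ at $x$, and define $f:W\to\G$ by $f(w)=\phi(w-x)$.
\begin{enumerate}
\item There are germs $D\subseteq W$ and $Z\subseteq\G$ such that $f$ factors through $Z$, and $f:D\to Z$ is finite and surjective.
\item If $f=0$, then $\phi$ vanishes on the formal group of $\gen{V}$.
\end{enumerate}
\end{lem}

\begin{proof}
Note that $W$ and $f$ are defined over $E(x)$. Let $r$ be the dimension of the scheme-theoretic fibre $f^{-1}(0)$. Choose functions $\ell_1,\dots,\ell_r$ on $W$ which form a system of parameters on this fibre, and let $D$ be their reduced zero locus. Then $f|_D$ is finite. Let $Z$ be its image.

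Let $\gamma$ be a curve in $W$, that is, a point of $V(L\ps{u})$ which reduces to $x$. As $x$ is generic, $\gamma=s(x)$ for an $E$-homomorphism $s:E(x)\to L\ps{u}$ lifting the inclusion. Consider the formal subscheme
\[ \Sigma=\{(w,u)\mid\phi(w-\gamma(u))=0\}\subseteq W\times\Spf L\ps{u}. \]
It is the completed base change of $f^{-1}(0)$ along $s$, so it has dimension $r+1$. Its intersection with $\{\ell_1=\dots=\ell_r=0\}$ has positive dimension, whereas the further intersection with $\{u=0\}$ has dimension zero. Hence there are a curve $\gamma'$ in $D$ and a non-zero $a\in uL\ps{u}$ with $f(\gamma(a(u)))=f(\gamma'(u))$. Substitution of $a(u)$ is injective, so $f\circ\gamma$ is a curve in $Z$. By (G3), this proves (1).

If $f=0$, then $\phi(w-x')$ vanishes on the germ of $V$ at every generic point $x'$. At a generic point of $V^{2l}$, the alternating sum $V^{2l}\to\gen{V}$ is flat, so it induces an injection of completed local rings. The pull-back of the translate of $\phi$ is a sum of $2l$ terms, each of which vanishes. This proves (2).
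\end{proof}

The second lemma deals with the slopes.

\begin{lem}\label{lem:slopes}
Let $g:\G(\m)\to\G(\M)$ be unipotent, and let $Y\subseteq\G$ be a germ. Assume that $v(g(z))\geq\kappa\,v(z)$ on $Y(\m)$ for some $\kappa>0$. Then the group generated by $Y(\m)$ is $H(\m)$ for a subgroup $H\subseteq\G$, and $g$ is the identity on $H(\m)$.
\end{lem}

\begin{proof}
Let $\mathcal C$ be the group of curves in $\G$ generated by the curves in $Y$. It is stable under substitutions $u\mapsto a(u)$. Choose $\gamma_1,\dots,\gamma_r\in\mathcal C$, with $r\leq\dim\G$ maximal, such that
\[ \Phi(u_1,\dots,u_r)=\gamma_1(u_1)+\dots+\gamma_r(u_r) \]
is a finite morphism. Let $H$ be its image.

For $\gamma\in\mathcal C$, the morphism $\Phi(u_1,\dots,u_r)-\gamma(u_0)$ is not finite, so its zero fibre contains a non-zero curve. The coordinate $u_0$ is non-zero on this curve, because $\Phi$ is finite. Hence $\gamma$ is a curve in $H$. By (G3), we get $Y\subseteq H$, and $(a,a')\mapsto\Phi(a)-\Phi(a')$ factors through $H$. By (G2), $H(\m)=\Phi(\m^r)$. So $H(\m)$ is the group generated by $Y(\m)$, and $H$ is a subgroup.

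A point $b=\Phi(a)$ is a signed sum of points of $Y(\m)$ of valuation at least $v(a)$. Applying (G1) to $\Phi$, we find $\kappa'>0$ with
\[ v(g(b))\geq\kappa\,v(a)\geq\kappa'v(b)\qquad\text{for all } b\in H(\m). \]
As $H$ is the product of its parts $H^\lambda$, it remains to consider $0\neq b\in H^\lambda(\m)$. Let $w$ be the component of $g(b)$ of a slope $\lambda'>\lambda$. The last inequality for $p^nb$, together with \eqref{eq:rate}, gives
\[ p^{n/\lambda'}v(w)\geq\kappa'p^{n/\lambda}v(b) \]
for arbitrarily large $n$. Hence $w=0$, and $g(b)=b$ by unipotence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ax}]
Let $g$ be unipotent with $\phi^\theta h=g\phi$, and take $W,f,D,Z$ from Lemma \ref{lem:image} with $E=F$. Let $\mathcal S$ be the set of sections $s:L\to\cO$ which are the identity on $F$, and put $z_s=\phi(s(x)-x)$. Since $x$ is generic, every point of $V(\cO)$ which reduces to $x$ equals $s(x)$ for some $s\in\mathcal S$. By (G2),
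\[ Z(\m)=\{z_s\mid s\in\mathcal S\}. \]
Again by (G2), a point of $Z^s(\m)$ has the form $\phi(w-s(x))$, where $w\in V(\cO)$ reduces to $x$. Hence
\begin{equation}\label{eq:translate}
z_s+Z^s(\m)\subseteq Z(\m)\qquad\text{for all } s\in\mathcal S.
\end{equation}
The point $s\theta(x)$ lies in $V^\theta(R)$ and reduces to $x$. Lemma \ref{lem:cocycle} says that $g(z_s)=f^\theta(s\theta(x))$. Hence
\begin{equation}\label{eq:parallel}
g\bigl(Z(\m)\bigr)\subseteq Z^\theta(\M).
\end{equation}

We show by induction on $\dim\G$ that $Z(\m)$ is a group. We may assume $Z\neq0$. Let $\lambda$ be the largest slope of $\G$ for which the reduced intersection $Y=Z\cap\G^{\geq\lambda}$ is non-zero. Then the projection $Y\to\G^\lambda$ is finite. For $z\in Y(\m)$, the point $g(z)$ lies in $Y^\theta(\M)$ by \eqref{eq:parallel} and unipotence, and it has the same projection to $\G^\lambda$ as $z$. So (G1) gives $v(g(z))\geq\kappa\,v(z)$. By Lemma \ref{lem:slopes}, $Y$ generates a subgroup $H\neq0$ on which $g$ is the identity.

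In particular $Y(\m)\subseteq Y^\theta(\M)$. Comparing coefficients of $T^n$ and using (G3), we see that the ideal of $Y$ is stable under all $\theta^{(n)}$. Modulo each power of the maximal ideal, it is thus spanned by polynomials over $C$. So $Y$ is defined over $C\subseteq F$, and $Y(\m)=Y^s(\m)\subseteq Z^s(\m)$ for $s\in\mathcal S$. Now \eqref{eq:translate} yields $Z(\m)+Y(\m)\subseteq Z(\m)$. Since $Z(\m)$ is closed and $-y=\lim(p^n-1)y$, we get $Z(\m)+H(\m)=Z(\m)$.

The map $g$ induces a unipotent map on $\G/H$, so the composite $\hat A\to\G/H$ satisfies the hypotheses of the theorem. By induction, the image of $Z(\m)$ in $(\G/H)(\m)$ is a group. As $Z(\m)$ is the full preimage, it is a group as well.

Thus $Z$ is a subgroup of $\G$, of dimension $\dim D\leq\dim V$. Lemma \ref{lem:image}(2), applied to $\hat A\to\G/Z$, shows that $\phi(\hat N)\subseteq Z$.
\end{proof}

\section{Algebraic solutions}\label{sec:algebraic}

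Theorem \ref{thm:ax} gives no information on the image of $x$ in $A/N$, which is a point over $F$. Such points are the subject of this section.

\begin{prop}\label{prop:algebraic}
Let $A'$ and $A''$ be abelian varieties over $C$ and $K$, respectively, with $\tau(A')=\tau(A'')=0$. Let $y'\in A'(F)$ and $y''\in A''(F)$ be such that $\loc(y'/C)$ generates $A'$ and $\loc(y''/K)$ generates $A''$, and let $\tilde y',\tilde y''$ be lifts. Let $\phi':\hat A'\to\G$ and $\phi'':\hat A''\to\G$ be homomorphisms to a standard group, with $(\phi'')^\theta h=\phi''$. If
\[ w=\phi'\mu(\tilde y')+(\phi'')^\theta\mu(\tilde y'') \]
has coefficients in $K$, then $\phi'=0$ and $\phi''=0$.
\end{prop}

We use two theorems of de Jong. First, for $p$-divisible groups over a discrete valuation ring of characteristic $p$, every homomorphism of the generic fibres extends uniquely \cite[Cor.~1.2]{dJ}. Second, for abelian varieties over a field finitely generated over $\FF_p$, one has $\Hom(A_1,A_2)\otimes\ZZ_p=\Hom(A_1[p^\infty],A_2[p^\infty])$ \cite[Thm.~2.6]{dJ}.

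\begin{lem}\label{lem:constant-quotient}
Let $A$ be an abelian variety over a finitely generated extension $M$ of $k$. If there is a non-zero homomorphism over $M$ from $A[p^\infty]$ to a standard group, then $\tau(A_{\overline M})>0$.
\end{lem}

\begin{proof}
Spread $A$ out to an abelian scheme over a smooth geometrically connected variety $S$ over some $\FF_q$, with $k(S)=M$. We may assume that $S$ has a rational point; let $A_0$ be the fibre there. Apply the extension theorem successively along a flag of subvarieties which are smooth at this point. For every $p$-divisible group $\cH$ over $k$, we obtain a specialisation map
\[ \Hom_M(A[p^\infty],\cH)\longrightarrow\Hom_k(A_0[p^\infty],\cH). \]
It is injective by rigidity of homomorphisms of $p$-divisible groups.

By hypothesis, the source is non-zero for some $\cH=\G_\lambda$. So $\lambda$ is a slope of $A_0$, and therefore $J=\Hom_M(A[p^\infty],A_0[p^\infty])\otimes\QQ$ is non-zero. Specialisation identifies $J$ with a left ideal of the semisimple algebra $\End_k(A_0[p^\infty])\otimes\QQ$, stable under the Galois group of $k/\FF_q$. The Frobenius of this Galois group acts through conjugation by the Frobenius endomorphism of $A_0$, so it acts semisimply. The elements $a\in J$ with $ba=b$ for all $b\in J$ form a non-empty stable affine subspace, which therefore has a fixed point. A multiple of it descends to a non-zero homomorphism $A[p^\infty]\to A_0[p^\infty]$ over $\FF_q(S)$. By the second theorem, $\Hom(A,A_0)\neq0$.
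\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:algebraic}]
The hypothesis does not depend on the lifts, because $\mu(T_pA')=0$ and $\mu(T_pA'')$ has coefficients in $K$.

Choose a finite algebraically independent tuple $b$ in $C$ such that $A'$ is defined over $C'=\overline{k(b)}$ and $y=(y',y'')$ is defined over $F'=\overline{KC'}$. Then $\phi'$ is defined over $C'$, and $\phi''$ over $K$. On $F'$, the map $\theta$ is Taylor expansion in $t$, with constants $C'$. There is also the Taylor expansion $\eta$ in $b$, given by $b\mapsto b+U$, with constants $K$. By uniqueness of extensions, $\theta$ commutes with $\eta$, and with every automorphism of $F'$ over $k(t,b)$. After multiplying $y$ by a power of $p$, we may assume that $y'$ is separable over $C'(t)$ and that $y''$ is separable over $K(b)$.

\medskip

In the first step, we assume $\phi''=0$, so that $w=\phi'(\theta(y')-y')$. Every conjugate of $y'$ over $KC'$ gives the same element $w$. The sum of the conjugates lies in $A'(KC')=A'(C')$, by Lemma \ref{lem:independent}. Hence a positive multiple of $w$ vanishes, and so $w=0$.

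Let $S$ be a $C'$-variety with function field $C'(t,y')$. The map $\theta$ identifies the germ of $S$ at its generic point with $\Spf L\ps{T}$, and $S\dashrightarrow\loc(y'/C')$ is flat at this point. So $w=0$ means that the morphism $f$ of Lemma \ref{lem:image} vanishes. Part (2) of that lemma gives $\phi'=0$.

This argument is symmetric in $K$ and $C'$. It therefore also shows that $\phi''=0$ as soon as the power series
\[ z(U)=\phi''(\eta(y'')-y'') \]
has coefficients in $C'$.

\medskip

In the second step, we assume $\phi'=0$. For a tuple $a$ in $\m$, let $s:L\to\cO$ be a section which on $F'$ is $\eta$ followed by $U\mapsto a$. By Lemma \ref{lem:cocycle}, and since $\theta$ and $\eta$ commute,
\[ z(a)=(\phi'')^\theta h\bigl(s(y'')-y''\bigr)=(\phi'')^\theta\bigl(s\theta(y'')-\theta(y'')\bigr)=z^\theta(a). \]
This holds for all $a$, so the coefficients of $z$ are constants of $\theta$. Hence $\phi''=0$.

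\medskip

In the third step, we treat the general case by taking conjugates. Let $M$ and $M'$ be finite extensions of $k(t)$ and $k(b)$ over which $A''$ and $A'$ are defined.

Let $\alpha\in\Aut(F'/MC'(y))$. It preserves $K$, and by transport of structure $\alpha\phi''$ again satisfies $(\alpha\phi'')^\theta h=\alpha\phi''$. Considering $\alpha w-w$, we see that $(\alpha\phi''-\phi'')^\theta\mu(\tilde y'')$ has coefficients in $K$. By the second step, $\alpha\phi''=\phi''$. As $K$ and $C'$ are linearly disjoint, these $\alpha$ restrict to an open subgroup of $\Aut(K/M)$. After enlarging $M$, the homomorphism $\phi''$ is thus invariant under $\Aut(K/M)$.

Now let $\alpha\in\Aut(F'/KM'(y))$. It fixes $w$, so
\[ (\alpha\phi'-\phi')\mu(\tilde y')+(\phi'')^\theta\mu(\alpha\tilde y''-\tilde y'')=0. \]
The second summand has coefficients in $K$. By the first step $\alpha\phi'=\phi'$, so the second summand vanishes.

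The Kummer homomorphism $\alpha\mapsto\alpha\tilde y''-\tilde y''$ has open image in $T_pA''$. Indeed, an alternating sum of $2l$ independent copies of $y''$ is a generic point of $A''$ over $K$. The Kummer homomorphism of a generic point is surjective over $K(A'')$, so it has open image over every finitely generated extension. On the other hand, it is the signed sum of the Kummer homomorphisms of the copies. We conclude that
\begin{equation}\label{eq:periods}
(\phi'')^\theta\mu(\tilde a)=0\quad\text{for every lift $\tilde a$ of a point } a\in A''[p^\infty](K).
\end{equation}

\medskip

In the last step, we extend $\phi''$ to $A''[p^\infty]$ over $M$. Choose $\eps$ with $M\subseteq K_\eps$ and adjoin the $t_j^\eps$ to $M$, so that $K_\eps$ is the separable closure of $M$. From $h(z)\equiv z$ we get $(\phi'')^\theta(z)\equiv\phi''(z)\bmod I_\eps$ for all $z\in\hat A''(\m)$. For $0<|n|<\eps$, the series $\theta^{(n)}\phi''$ therefore has valuation at least $\eps-|n|$ at every $z$. But a non-zero series over $K$ takes values of arbitrarily small valuation. So these series vanish. By \eqref{eq:depth}, $\phi''$ is defined over $K_\eps$, and hence over $M$ by Galois invariance.

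Push out the connected--\'etale sequence of $A''[p^\infty]$ along $\phi''$. This gives, over $M$, an extension $\mathcal E$ of the \'etale quotient by $\G$, and a homomorphism $\Phi:A''[p^\infty]\to\mathcal E$ which is bijective on $K$-points. For $a\in A''[p^\infty](K)$ we have $[\tilde a]\equiv a\bmod I_\eps$. So \eqref{eq:periods} gives
\[ \theta(\Phi(a))-\Phi(a)=\Phi(\theta(a)-a)=0\quad\text{in }\mathcal E(R/I_\eps). \]
By \eqref{eq:depth}, all $K$-points of $\mathcal E$ are separable over $M$. They form an \'etale subgroup which splits the extension. Hence $\phi''$ extends to a homomorphism $A''[p^\infty]\to\G$ over $M$. Lemma \ref{lem:constant-quotient} gives $\phi''=0$, and then $\phi'=0$ by the first step.
\end{proof}

\section{Unlikely intersections in abelian varieties}\label{sec:main}

We now come to the two parts of the Main Theorem, starting with the second.

\begin{thm}\label{thm:non-density}
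Let $A$ be an abelian variety over an algebraically closed field $K$ of characteristic $p$. Let $X$ be a subvariety which generates $A$, and let $\Gamma\subseteq A(K)$ be a subgroup of finite rank. Then the union of the sets $X\cap(\Gamma+B)$, over all abelian subvarieties $B$ with $\codim B>\dim X+\max\{\tau(A)-1,0\}$, is not Zariski dense in $X$.
\end{thm}

The data $A$, $X$, $\Gamma$ are defined over an algebraically closed subfield of finite transcendence degree, and so are all the sets $X\cap(\gamma+B)$. We may therefore assume that $K$ is as in the previous sections.

A sequence of integers $n=(n_i)$ defines an automorphism $\sigma_n:(a_i)\mapsto(a_i^{p^{n_i}})$ of $K^*$, which preserves $k$. Up to an automorphism of the coefficients, it replaces $T$ by $T^{p^{n_i}}$ in $\theta(a_i)$. If $n_i\to\infty$, then $\sigma_n(K)\subseteq C$. The next lemma is the normalisation described in the introduction.

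\begin{lem}\label{lem:rescaling}
Let $x\in A(K^*)$ with $\loc(x/K)=X$. There are an isogeny $A\to A_0\times\dots\times A_r$, $x\mapsto(x_0,\dots,x_r)$, and sequences $n_0=0,n_1,\dots,n_r$ with $n_{j+1,i}-n_{j,i}\to\infty$, such that the following holds for $\sigma_j=\sigma_{n_j}$.
\begin{enumerate}
\item $\sigma_jx_j\in A_j^{\sigma_j}(L)$ for all $j$.
\item $P_0=\loc(x_0/K)$ generates $A_0$, and $P_j=\loc(\sigma_jx_j/C)$ generates $A_j^{\sigma_j}$ for $j\geq1$.
\item $\sum_j\dim P_j\leq\dim X$.
\end{enumerate}
\end{lem}

\begin{proof}
If $x\in A(L)$, take $r=0$. Otherwise choose affine coordinates for $x$. Let $n_i\geq0$ be minimal such that the $p^{n_i}$-th powers of their $i$-th components lie in $K_1$. Then $n_i\to\infty$. For $\sigma=\sigma_n$, the variety $A^\sigma$ is defined over $C$, and $\sigma x$ lies in $A^\sigma(L)$ but not in $A^\sigma(C)$. So $\gen{\loc(\sigma x/C)}=N^\sigma$ for a non-zero abelian subvariety $N\subseteq A$.

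Choose an isogeny $A\to A/N\times N$ whose first component is the projection, and let $(x',x'')$ be the image of $x$. Then $\sigma x'$ is a $C$-point, and $\loc(\sigma x''/C)$ generates $N^\sigma$. Since $\sigma(K(x'))\subseteq C$,
\[ \dim\loc(\sigma x''/C)\leq\trdeg\bigl(K(x)/K(x')\bigr). \]
Take $N$ as the last factor and $n$ as the last sequence, and repeat the construction with $x'$ in $A/N$. The next sequence $n'$ satisfies $n_i-n'_i\to\infty$, because $\sigma x'$ is a $C$-point. The process stops since the dimension drops, and (3) follows from additivity of transcendence degrees.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:non-density}]
Put $d=\dim X$, and assume that the union is dense. As $K$ is countable, there is a sequence of points $\xi_i\in X\cap(\Gamma+B_i)$, with $B_i$ as in the theorem, which has only finitely many terms in each proper closed subset of $X$. It defines $x\in A(K^*)$ with $\loc(x/K)=X$. For almost all $i$, the codimension of $B_i$ has the same value $c$, and
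\begin{equation}\label{eq:c}
c>d,\qquad c>d+\tau(A)-1.
\end{equation}

Apply Lemma \ref{lem:rescaling}, and replace all data by their images under the isogeny, so that $A=\prod A_j$. Choose isogenies $\chi_j$ over $K$ from the $\hat A_j$ to standard groups. Let $\chi:\hat A\to\G$ be their product, and let $g=\prod g_j$ be the map of Proposition \ref{prop:transport}. Put
\[ A^\flat=\prod A_j^{\sigma_j},\qquad\chi^\flat=\prod\chi_j^{\sigma_j},\qquad x^\flat=(\sigma_jx_j)_j\in A^\flat(L). \]
The factor with $j=0$ is defined over $K$, and the others over $C$. Hence $(\chi^\flat)^\theta h=g^\flat\chi^\flat$ with the unipotent map $g^\flat=g_0\times\id$.

Let $\rho_i=\prod_j\Fr^{n_{j,i}}$. We regard it both as an endomorphism of $\G$ and as an isogeny from $A$ to the product $A_i^\flat$ of the corresponding Frobenius twists. Let $\chi_i^\flat$ be the twist of $\chi$, so that $\chi_i^\flat\rho_i=\rho_i\chi$. Then $(A^\flat,\chi^\flat,x^\flat)$ is the ultraproduct of the triples $(A_i^\flat,\chi_i^\flat,\rho_i\xi_i)$.

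\medskip

In the first step, we pass to a limit of the $B_i$. The subgroup $\cB_i=\rho_i\chi(\hat B_i)$ of $\G$ has codimension $c$. So it is the kernel of a homomorphism $\psi_i:\G\to\cH$ with a right inverse $\iota_i$. Here $\cH$ is a standard group of dimension $c$, which is the same for almost all $i$. The modules of homomorphisms are compact, so $\psi=\lim\psi_i$ and $\iota=\lim\iota_i$ exist, and $\psi\iota=\id$. Thus
\[ \phi=\psi\chi^\flat:\hat A^\flat\to\cH \]
is surjective.

Since $h$ commutes with the inclusion $B_i\to A$, the map $\rho_ig\rho_i^{-1}$ sends $\cB_i(\m)$ into $\cB_i(\M)$. That is,
\[ \psi_i\circ\rho_ig\rho_i^{-1}\circ(\id-\iota_i\psi_i)=0. \]
By Proposition \ref{prop:transport}(1), the maps $\rho_ig\rho_i^{-1}$ converge pointwise to $g^\flat$. By linearity, they converge uniformly on each finitely generated $\ZZ_p$-module $\End(\G)z$. In the limit we get $\psi g^\flat=g'\psi$, where $g'=\psi g^\flat\iota$ is unipotent. So $\phi^\theta h=g'\phi$, and $\phi$ is horizontal.

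\medskip

In the second step, we find the equation satisfied by $x^\flat$. Choose lifts $\tilde\xi_i\in\tilde\Gamma+\tilde B_i(K)$, and put
\[ w_i=\psi_i\rho_i\chi^\theta\mu(\tilde\xi_i)=\psi_i(\chi_i^\flat)^\theta\mu(\rho_i\tilde\xi_i). \]
In the first expression, the summand from $\tilde B_i(K)$ contributes zero. So $w_i$ lies in the $\QQ_p$-span $Q$ of $\Hom(\G,\cH)\cdot\chi^\theta\mu(\tilde\Gamma)$. This space has finite dimension by Proposition \ref{prop:transport}(3), and its elements have coefficients in $K$. By Lemma \ref{lem:rescaling}(1), there is $\eps$ such that $A_i^\flat$ and $\rho_i\xi_i$ are defined over $K_\eps$ for almost all $i$. The second expression then shows $v(w_i)\geq\eps$. By compactness, $w=\lim w_i$ exists in $Q$.

The sequences $\rho_i\tilde\xi_i$ define, term by term, a lift $\tilde x^\flat$ of $x^\flat$. Its terms are algebraic over $L$, so $\tilde x^\flat\in\tilde A^\flat(L)$. We claim that
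\begin{equation}\label{eq:limit}
\phi^\theta\mu(\tilde x^\flat)=w.
\end{equation}
Fix $m>0$. For almost all $i$, we have $\psi(\chi_i^\flat)^\theta\mu(\rho_i\tilde\xi_i)\equiv w\bmod I_m$. This congruence involves only the terms of $\rho_i\tilde\xi_i$ up to a fixed index $n$ with $p^n\eps\geq m$, and the coefficients of $\psi\chi_i^\flat$ of degree less than $m/\eps$. These lie in one field $K_{\eps'}$ for almost all $i$. So the congruence is an identity in the fixed finite-dimensional algebra obtained by truncating $K[T^{\eps'}]$ in degree $m$. By \L o\'s's theorem it holds in the ultraproduct. As $m$ was arbitrary, \eqref{eq:limit} follows.

\medskip

In the third step, we count dimensions. Let $V=\loc(x^\flat/F)$ and $N=\gen{V}$. Then $V$ lies in $P=\prod P_j$, which generates $A^\flat$ and has dimension at most $d$. By Theorem \ref{thm:ax} and \eqref{eq:c},
\[ \dim\phi(\hat N)\leq\dim V\leq d<c. \]
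Hence $N\neq A^\flat$. This forces $V\neq P$, so in fact $\dim V\leq d-1$. Put $N^+=N+(A^\flat)^{\iso}$. As the $\sigma_j$ preserve $k$, we have $\tau(A^\flat)=\tau(A)$, and therefore
\[ \dim\phi(\hat N^+)\leq d-1+\tau(A)<c. \]
So $\cH/\phi(\hat N^+)$ is a non-zero standard group. The map $g'$ induces a unipotent map on it, because $h$ commutes with $N^+\to A^\flat$. Let $\cH_1$ be its quotient of smallest slope, on which this map is the identity. Then $\phi$ induces a non-zero homomorphism $\phi_1$ from the formal group of $A^\flat/N^+$ to $\cH_1$, with $\phi_1^\theta h=\phi_1$. If $\tilde y$ is the image of $\tilde x^\flat$, then $\phi_1^\theta\mu(\tilde y)$ has coefficients in $K$ by \eqref{eq:limit}.

For $j<l$ we have $\sigma_j^{-1}\sigma_l(K)\subseteq C$, so $\sigma_j(K)$ and $\sigma_l(K)$ are linearly disjoint over $k$. By Lemma \ref{lem:independent}, two different factors $A_j^{\sigma_j}$ share no non-isotrivial simple isogeny factor. Since $N^+$ contains $(A^\flat)^{\iso}$, it is therefore a product $\prod N_j$. Thus
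\[ A^\flat/N^+=A''\times A',\qquad A''=A_0/N_0,\qquad A'=\prod\nolimits_{j\geq1}A_j^{\sigma_j}/N_j, \]
with $\tau(A')=\tau(A'')=0$. Let $(y'',y')$ be the image of $x^\flat$. By Lemma \ref{lem:rescaling}(2), $\loc(y''/K)$ generates $A''$, and $\gen{\loc(y'/C)}$ maps onto each factor of $A'$. These factors have pairwise no common isogeny factor, so $\loc(y'/C)$ generates $A'$. Proposition \ref{prop:algebraic} now gives $\phi_1=0$, a contradiction.
\end{proof}

\begin{exmp}\label{ex:sharp}
Let $\tau(A)\geq1$, and choose an isogeny onto $A^{\iso}$ from an abelian variety over $k$. Let $Y\subseteq A^{\iso}$ be the image of a generating curve defined over $k$. The torsion points are dense in $Y$. If $A_1$ is a complement of $A^{\iso}$ up to isogeny, then $X=Y+A_1$ generates $A$, and its torsion points are dense. Here $B=0$ has codimension exactly $\dim X+\tau(A)-1$. For $\tau(A)=0$, take $X=A$ and $B=0$. So there is no $A$ for which the bound in Theorem \ref{thm:non-density} can be lowered.
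\end{exmp}

The passage to optimal subvarieties is formal, and follows arguments which are standard in characteristic zero.

\begin{thm}\label{thm:zp}
Let $A$ be an abelian variety over an algebraically closed field $K$ of characteristic $p$. Every subvariety of $A$ has only finitely many optimal subvarieties if and only if $\tau(A)\leq1$.
\end{thm}

\begin{proof}
If $\tau(A)\geq2$, the curve $Y$ of Example \ref{ex:sharp} has positive defect. Its infinitely many torsion points have defect zero, so they are optimal in $Y$.

Let $\tau(A)\leq1$. This condition passes to abelian subvarieties and to larger algebraically closed fields. We first prove the following statement.
\begin{itemize}
\item[($*$)] If $X$ lies in no proper torsion coset of $A$, then the points of $X$ which lie in torsion cosets of codimension larger than $\dim X$ are not dense in $X$.
\end{itemize}
Let $N=\gen{X}$ and $a\in X(K)$, so that $X-a$ generates $N$. Let $\Gamma\subseteq N(K)$ be the division hull of $\Hom(A,N)a$, which has finite rank. Suppose that $\xi\in X(K)$ lies in a torsion translate of $B$. Then $X$ lies in a torsion translate of $B+N$, so $B+N=A$. Hence the abelian subvariety $B'=(B\cap N)^0_{\mathrm{red}}$ has codimension $\codim B$ in $N$. Let $\beta:A\to A/B$ be the projection, and choose $\beta':A/B\to N$ such that $\beta\beta'$ is multiplication by some $n\geq1$. The point $n(\xi-a)+\beta'\beta(a)$ of $N$ has torsion image under $\beta$. It follows that $\xi-a\in\Gamma+B'$. Theorem \ref{thm:non-density} for $X-a\subseteq N$ now gives ($*$).

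Next we show that, for any $X$, the subvarieties $Y\subseteq X$ with $\delta(Y)<\delta(X)$ do not have dense union. After translating by a torsion point and shrinking $A$, we may assume that $X$ lies in no proper torsion coset. Suppose that the union is dense. Passing to a subfamily with dense union, we may assume that all $Y$ have the same dimension $r$, and that one coordinate projection $X\dashrightarrow\mathbb A^r$ is dominant on all of them. Each $Y$ lies in a torsion coset of codimension larger than $\dim X-r$.

Let $X'$ be the closure of a component of the geometric generic fibre of this projection. It is a subvariety of dimension $\dim X-r$ over $\overline{K(\mathbb A^r)}$, and the points coming from the $Y$ are dense in it. It contains a generic point of $X$ over $K$, so it lies in no proper torsion coset. This contradicts ($*$).

An optimal subvariety $Y\neq X$ satisfies $\delta(Y)<\delta(X)$. So all these $Y$ lie in finitely many proper subvarieties of $X$, and each is optimal in one of them. Induction on $\dim X$ finishes the proof.
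\end{proof}

\end{document}
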